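# Intermediate crossed products: a stabilizer criterion, and failure for exact groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suzuki proved that the C\*-algebras between $C_0(X)\rtimes_r\Gamma$ and $C_0(Y)\rtimes_r\Gamma$ correspond to the intermediate factors of $Y\to X$, provided $\Gamma$ acts freely and has the approximation property (AP). We replace freeness by a condition on stabilizers. We then settle the question left open about the group: the AP cannot be weakened to exactness, nor to any other analytic condition. To show this we prove that there is a finitely generated exact group without Roe's invariant translation approximation property.

## 1. Introduction

Let $\pi:Y\to X$ be a proper factor map of locally compact $\Gamma$-spaces. Say that $\pi$ **splits** if every C\*-algebra between $C_0(X)\rtimes_r\Gamma$ and $C_0(Y)\rtimes_r\Gamma$ equals $C_0(Z)\rtimes_r\Gamma$ for an intermediate factor $Z$. The C\*-part of Suzuki's main theorem [Su20] says that $\pi$ splits if $\Gamma$ acts freely on $X$ and has the AP of Haagerup and Kraus [HK].

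### Previous results

*The action.* Ochi [Oc] weakened freeness to the condition that points with nontrivial stabilizer have one-point fibres. Amrutam, Hirshberg and Seth [AHS] gave noncommutative freeness conditions. When $X$ is a point, splitting is known for particular classes of actions [Am, HL, AKP].

*The group.* These splitting theorems all assume the AP. Suzuki showed that his theorem fails for non-exact groups [Su20, Proposition 2.7]. The underlying problem is whether an element with Fourier coefficients in an invariant subalgebra lies in the crossed product of that subalgebra. For exact groups without the AP he wrote that "nothing is known" [Su20, Remark 3.5].

The scalar case of this problem is due to Roe [Ro, §11.5.3]. A group has the *invariant translation approximation property* (ITAP) if
$$C_u^*(\Gamma)\cap L\Gamma=C_r^*\Gamma,\qquad\text{where } C_u^*(\Gamma)=\ell^\infty(\Gamma)\rtimes_r\Gamma .$$
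Zacharias [Za] proved that the AP implies the ITAP. Variants with coefficients in arbitrary operator *spaces* characterize the AP among exact groups [Za, KU, Su17], but they give no counterexample for subalgebras. Katsura and Uuye [KU] record the conjecture that every countable group has the ITAP. Houdayer and Le Bars [HL] recently identified the ITAP as an obstacle to a C\*-algebraic factor theorem for higher rank lattices. To my knowledge, no group without the ITAP, exact or not, was known.

### New results

**Theorem A.** *Let $\Gamma$ have the AP and let $\pi:Y\to X$ be a proper factor map. The following are equivalent.*

1. *For every $x\in X$, the factor map of $\Gamma_x$-spaces $\pi^{-1}(x)\to\{x\}$ splits.*
2. *The map $\pi$ splits, and so does its pullback along every continuous injective $\Gamma$-map $X'\to X$ from a locally compact $\Gamma$-space.*

Condition (1) is trivial when $\Gamma_x=1$ or the fibre is a point, so Theorem A contains the theorems of Suzuki and Ochi. It also allows the actions of [Am, HL] as fibres. A simpler new case is a stabilizer of order two acting freely on a two-point fibre, since $\mathbb C^2\subset M_2$ is a maximal C\*-subalgebra.

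The main results concern the group. Call a class of countably infinite groups *analytic* if it is an analytic subset of the Polish space of group laws on $\mathbb N$. Borel classes are analytic, and so is the class of exact groups.

**Theorem B.** *There is a finitely generated exact group without the ITAP. More generally, every analytic class that contains all countably infinite groups with the AP contains a group without the ITAP.*

**Theorem C.** *Every countable group without the ITAP has a factor map between free minimal Cantor systems that does not split. Hence the AP in Suzuki's theorem cannot be replaced by exactness, nor by any weaker analytic condition.*

**Corollary D.** *There is an exact group $\Gamma$ such that $C_r^*\Gamma$ fails Wassermann's slice map property (S) for C\*-subalgebras [Wa].*

The proof of Theorem B is an existence proof. It does not decide whether $\mathrm{SL}_3(\mathbb Z)$ has the ITAP.

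### Method

We attach ordinal ranks to attempts to build a counterexample by successive approximation. If all groups in an analytic class had the ITAP, these ranks would have a countable bound (§4). We construct groups with the AP and arbitrarily large rank (§§5–7).

Wesolek and Williams [WW] used such a boundedness argument to separate amenable from elementary amenable groups. Our basic estimate is the row–column splitting of free generators [PS, HP]. The proof of Lemma 6.2 adapts the duality argument of Pisier and Haagerup in [Pi]. Lemma 7.1 is the standard argument for asymptotically abelian actions [LR].

We use the following facts from [HK] and [BO, §12.4]. Free groups and amenable groups have the AP. The AP passes to subgroups, extensions and increasing unions, and it implies exactness. "Minimax" means Ky Fan's theorem for a function that is convex in one variable, and affine and continuous in a second variable ranging over a compact convex set.

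## 2. Proof of Theorem A

Let $E$ be the canonical conditional expectation. Under the AP, an element whose Fourier coefficients lie in a closed subspace $V$ lies in the closed span of $V\Gamma$ [Su17, Proposition 3.4]. So splitting is equivalent to $E(D)\subset D$ for every intermediate algebra $D$. Write $Y_x=\pi^{-1}(x)$.

**(2)⇒(1).** Take $X'=\Gamma/\Gamma_x$ with the discrete topology. The pulled-back inclusion is
$$\mathbb K(\ell^2X')\otimes C_r^*\Gamma_x\subset \mathbb K(\ell^2X')\otimes (C(Y_x)\rtimes_r\Gamma_x).$$
On the corner at the trivial coset, $E$ is the canonical expectation of $C(Y_x)\rtimes_r\Gamma_x$. Apply (2) to $\mathbb K\otimes D_0$, where $D_0$ is an intermediate algebra for the fibre.

**(1)⇒(2).** These pullbacks do not change stabilizers or fibres, so it suffices to treat $\pi$. Let $D$ be intermediate and $x\in X$. Let $\Theta_x$ be the expectation onto $C_0(Y)\rtimes_r\Gamma_x$ followed by restriction to $C(Y_x)\rtimes_r\Gamma_x$. Let $f\in C_c(X)$ satisfy $0\le f\le1$ and $f=1$ near $x$. As the support of $f$ shrinks to $x$,
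$$\Theta_x(afb)\to\Theta_x(a)\Theta_x(b),\qquad \limsup\|faf\|\le\|\Theta_x(a)\|.\tag{2.1}$$
The first statement is checked on monomials. For the second, $fu_gf=0$ eventually if $g\notin\Gamma_x$, so we may assume $a\in C_0(Y)\rtimes_r\Gamma_x$. By exactness of $\Gamma_x$, the kernel of restriction is $C_0(Y\setminus Y_x)\rtimes_r\Gamma_x$. Every $c$ in this kernel satisfies $\|fc\|\to0$, which gives the inequality.

By (2.1), the closure of $\Theta_x(D)$ is a C\*-algebra containing $C_r^*\Gamma_x$. By (1) it is $E$-invariant. Given $a\in D$ and $\varepsilon>0$, there is therefore $b_x\in D$ with $\|\Theta_x(E(a)-b_x)\|<\varepsilon$. By (2.1), $\|f(E(a)-b_x)f\|<\varepsilon$ for some $f$ equal to $1$ on an open neighbourhood $V_x$ of $x$.

Choose a compact $C\subset X$ with $|E(a)|<\varepsilon$ off $\pi^{-1}(C)$. Choose finitely many functions $f_i\ge0$, supported in sets $V_{x_i}$, with $\sum f_i^2\le1$ and equality on $C$. Then
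$$\Big\|E(a)-\sum_i f_ib_{x_i}f_i\Big\|\le2\varepsilon .$$
The sum lies in $D$, so $E(a)\in D$. ∎

## 3. Theorem B implies Theorem C and Corollary D

Let $R\in (C_u^*(\Gamma)\cap L\Gamma)\setminus C_r^*\Gamma$. Its Fourier coefficients are scalars.

**Proof of Theorem C.** We have $R\in C(Y_0)\rtimes_r\Gamma$ for some invariant unital subalgebra $C(Y_0)\subset\ell^\infty(\Gamma)$ generated by countably many projections. Every countably infinite group has a free minimal Cantor system $X$ with an invariant probability measure [El]. Let $Y$ be a minimal closed invariant subset of $X\times Y_0$. It is a free minimal Cantor system and it projects onto $X$.

Let $D\subset C(Y)\rtimes_r\Gamma$ consist of the elements with all Fourier coefficients in $C(X)$. The convolution formula for the coefficients of a product converges in norm, so $D$ is an intermediate C\*-algebra with $E(D)=C(X)$. It contains the image of $R$.

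If that image lay in $C(X)\rtimes_r\Gamma$, integration over $X$ would give an element of $C_r^*\Gamma$ with the same coefficients as $R$. This is impossible. So $D\neq E(D)\rtimes_r\Gamma$, and $Y\to X$ does not split. ∎

**Proof of Corollary D.** Take $\Gamma$ exact. Let $\Delta:C_u^*(\Gamma)\to C_u^*(\Gamma)\otimes C_r^*\Gamma$ be the \*-homomorphism $a\lambda_g\mapsto a\lambda_g\otimes\lambda_g$. The element $\Delta(R)$ commutes with right translations in the first factor. So $(\mathrm{id}\otimes\psi)\Delta(R)\in L\Gamma$ for every $\psi\in(C_r^*\Gamma)^*$.

Property (S) would give $\Delta(R)\in L\Gamma\otimes_{\min}C_r^*\Gamma$. But the isometry $V\delta_g=\delta_g\otimes\delta_g$ satisfies $V^*\Delta(R)V=R$ and $V^*(L\Gamma\otimes_{\min}C_r^*\Gamma)V\subset C_r^*\Gamma$. ∎

## 4. Ranks

From now on all groups are countable, and group elements are identified with their canonical unitaries.

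### 4.1 A functorial boundary

For a group $N$ put
$$\Omega_N=\prod_{(F,k)}\partial F .$$
Here $F$ runs over the subgroups of $N$ that are free of finite rank at least $2$, the space $\partial F$ is the space of ends, and $k\in\mathbb N$. An empty product is a point.

An injective homomorphism $N\to N'$ induces a coordinate projection $\Omega_{N'}\to\Omega_N$, functorially. In particular $N$ acts on $\Omega_N$ through its inner automorphisms. On a coordinate $(F,k)$, the subgroup $F$ acts by its usual boundary action. Put
$$\mathcal A(N)=C(\Omega_N)\rtimes_rN .$$
Injective homomorphisms induce unital embeddings of these algebras, functorially. The inner automorphism of $N$ defined by $g$ induces conjugation by the unitary $g$.

Let $\mathcal A_l(N)$ be the subalgebra generated by $N$ and the functions of the coordinates $(F,k)$ with $k\ge l$. For countable ordinals $\alpha$, define recursively:

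* $\mathcal N_\alpha(N)$ is the set of bounded sequences $(T_k)$ in $\mathcal A(N)$ such that $\operatorname{dist}(T_k,\mathcal A_l(N))\to0$ for all $l$, and $q_\beta(T_k)\to0$ for all $\beta<\alpha$.
* $q_\alpha(T)=\inf\{\limsup_k\|T-T_k\|:(T_k)\in\mathcal N_\alpha(N)\}$.

The following statements hold by simultaneous induction on $\alpha$.

* $\mathcal N_\alpha(N)$ is a C\*-algebra containing $\ell^\infty(\mathbb N,C_r^*N)$. We regard $C_r^*N$ as the constant sequences.
* $q_\alpha$ is a \*-invariant seminorm, bounded by the distance to $C_r^*N$.
* $q_\alpha(ST)\le q_\alpha(S)\|T\|+2\|S\|q_\alpha(T)$. To see this, write $ST-S_kT_k=(S-S_k)T+S_k(T-T_k)$.
* Injective homomorphisms map $\mathcal N_\alpha$ into $\mathcal N_\alpha$ and do not increase $q_\alpha$.

Also $q_\alpha$ increases with $\alpha$, and $\operatorname{dist}(T,\mathcal A_l(N))\le q_0(T)$ for all $l$.

Sections 5–7 prove the following.

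**Proposition 4.1.** *For every countable ordinal $\alpha$ there are a countably infinite group $N$ with the AP and $T\in\mathcal A(N)$ such that $q_\alpha(T)<1$ and $\operatorname{dist}(T,C_r^*N)>10$.*

### 4.2 Proposition 4.1 implies Theorem B

For $y\in\Omega_N$, let $T\mapsto T_y\in C_u^*(N)$ be the regular representation in which $a\in C(\Omega_N)$ acts by $\delta_g\mapsto a(gy)\delta_g$. Then $\|T\|=\sup_y\|T_y\|$. The right regular representation $\rho$ satisfies $\rho_gT_y\rho_g^*=T_{gy}$. We claim that
$$\|T_y-T_{y'}\|\le2q_0(T)\qquad(y,y'\in\Omega_N).\tag{4.1}$$
Let $y_l$ agree with $y$ in the coordinates with $k<l$ and with $y'$ in the others. Then $T_{y_l}\to T_y$ in norm, because $T$ is approximated by elements that depend on finitely many coordinates. Moreover $\|T_{y_l}-T_{y'}\|\le2\operatorname{dist}(T,\mathcal A_l(N))$. This proves (4.1).

Let $\mathcal C$ be an analytic class containing all countably infinite groups with the AP. Let $\mathcal P$ be the set of triples $(G,R,k)$ with $G\in\mathcal C$, $R\in C_u^*(G)$, $k\ge0$ an integer, and
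$$\sup_g\|\rho_gR\rho_g^*-R\|\le2^{1-k},\qquad \operatorname{dist}(R,C_r^*G)>2^{2-k}.$$
For members of $\mathcal P$, write $(G,R',k+1)\prec(G,R,k)$ if $\|R'-R\|\le2^{-k}$.

This relation is analytic. Indeed, code operators by matrices in $\mathbb C^{\mathbb N\times\mathbb N}$. The operator norm is Borel, hence so are the two displayed conditions. Membership in $C_u^*(G)$ asserts the existence of a sequence of bounded finite-propagation matrices converging to $R$.

Along an infinite descending chain starting at $(G,R,k)$, the operators converge to an element of $C_u^*(G)\cap LG$ within $2^{1-k}$ of $R$. This limit is not in $C_r^*G$.

Suppose every group in $\mathcal C$ has the ITAP. Then $\prec$ is well founded. By the Kunen–Martin theorem, a well-founded analytic relation has countable rank [Ke, Theorem 31.1].

On the other hand, let $G$ have the AP and fix $y\in\Omega_G$. We claim:

> If $q_\alpha(T)<2^{-k}$ and $\operatorname{dist}(T_y,C_r^*G)>2^{2-k}$, then $(G,T_y,k)$ lies in $\mathcal P$ and has rank at least $\alpha$.

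Membership follows from (4.1). For $\beta<\alpha$, the definition of $q_\alpha$ gives $T'$ with $\|T'-T\|<2^{-k}$ and $q_\beta(T')<2^{-k-1}$. Then $\operatorname{dist}(T'_y,C_r^*G)>2^{1-k}$. By induction, $(G,T'_y,k+1)$ is a predecessor of rank at least $\beta$. This proves the claim.

By Proposition 4.1 and (4.1), the claim applies with $k=0$ for every countable $\alpha$. This contradicts the Kunen–Martin theorem. So some $G\in\mathcal C$ fails the ITAP.

A group $G$ is exact if and only if there is a sequence of finite-propagation positive definite kernels on $G$ tending to $1$ uniformly on each set $\{(s,t):st^{-1}=g\}$ [BO, Theorem 5.1.6]. This is an analytic condition, so $G$ can be taken exact.

Finally, let $R\in C_u^*(G)\cap LG$ have distance $\delta>0$ from $C_r^*G$. Choose $R_0$ with $\|R-R_0\|<\delta/2$ whose Fourier support is finite, and let $\Gamma$ be the subgroup this support generates. Block-diagonal compression along the cosets $\Gamma g$ fixes $R_0$. It therefore sends $R$ to some $R'\in L\Gamma$ with $\|R-R'\|<\delta$, so $R'\notin C_r^*\Gamma$. On $\ell^2\Gamma$, the operator $R'$ is the compression of $R$ and lies in $C_u^*(\Gamma)$. Thus $\Gamma$ is finitely generated, exact, and fails the ITAP. ∎

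## 5. The groups

### 5.1 Constants and a norm estimate

Fix an infinite hyperbolic group $\Lambda_*$ with property (T). Every countable group embeds in a quotient of $\Lambda_*$ [Ol]. By property (T), we can fix $m\ge10^4$ and $\kappa_1,\dots,\kappa_m\in\Lambda_*$ such that
$$\Big\|\frac1m\sum_ju(\kappa_j)-P\Big\|\le10^{-4}\tag{5.1}$$
in every unitary representation $u$, where $P$ is the projection onto the invariant vectors. For instance, list all words of a large fixed length in a finite symmetric generating set containing $1$.

For a finite family in a C\*-algebra, put
$$\operatorname{row}(x_i)=\Big\|\sum x_ix_i^*\Big\|^{1/2},\qquad \operatorname{col}(x_i)=\Big\|\sum x_i^*x_i\Big\|^{1/2}.$$
For a state $\omega$ and a family of $n$ elements, Cauchy–Schwarz gives
$$\Big|\frac1n\sum\omega(x_i)\Big|\le n^{-1/2}\min\{\operatorname{row}(x_i),\operatorname{col}(x_i)\}.\tag{5.2}$$

Let $F$ be free of finite rank at least $2$. Let $e_s\in C(\partial F)$ be the indicator of the reduced words beginning with the letter $s$. Since $(1-e_s)s=se_{s^{-1}}$, as $s$ runs over a basis we have
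$$\operatorname{row}(e_ss)\le1,\qquad\operatorname{col}((1-e_s)s)\le1.\tag{5.3}$$
Splitting $s=e_ss+(1-e_s)s$ and applying Cauchy–Schwarz gives
$$\Big\|\sum_s x_s\otimes s\Big\|\le\operatorname{row}(x_s)+\operatorname{col}(x_s).\tag{5.4}$$

**Lemma 5.1.** *Let $\theta$ be a homomorphism from $G$ to a free group, and let $s_{ij}$ be finitely many distinct basis elements. Suppose $d_{ij}\in\mathcal A(G)$ lies in the closed span of $C(\Omega_G)\theta^{-1}(s_{ij})$. Then the row and column norms of $(\sum_jd_{ij})_i$ are both at most $\operatorname{row}(d_{ij})+\operatorname{col}(d_{ij})$.*

*Proof.* By Fell absorption, $ag\mapsto ag\otimes\theta(g)$ is an injective \*-homomorphism. It sends $d_{ij}$ to $d_{ij}\otimes s_{ij}$. Apply (5.4) with coefficients $E_{1i}\otimes d_{ij}$, and then with $E_{i1}\otimes d_{ij}$, where the $E_{ab}$ are matrix units. ∎

### 5.2 Systems

A **system** $X=(N,\varphi,\Sigma)$ consists of:

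* a countable group $N$ with the AP;
* a state $\varphi$ on $C_r^*N$;
* a countable group $\Sigma$ acting on $N$ by automorphisms that preserve $\varphi$.

The action need not be faithful, and $\Sigma$ need not have the AP. A morphism is an equivariant pair of injective homomorphisms that preserves the states. The trivial system $\mathbf 1$ is initial. Countable directed colimits exist and are increasing unions.

An **enlargement** is a functor $\mathsf F$ from systems to systems together with a natural morphism $\iota_X:X\to\mathsf F(X)$. A map of enlargements is a natural transformation compatible with $\iota$. (To avoid proper classes, one may work with hereditarily countable sets throughout.) We need two enlargements and two operations on enlargements.

**Doubling.** Put
$$\mathsf D(X)=(N\times N,\ \varphi\otimes\varphi,\ (\Sigma\times\Sigma)\rtimes\mathbb Z/2),$$
where $\mathbb Z/2$ swaps the factors and $\iota$ is the first coordinate.

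**The wreath enlargement $\mathsf B$.** Put $S=\Sigma\times\mathbb N$, with projection $p:S\to\Sigma$. Let $\Sigma$ act on $S$ by conjugation in the first coordinate. Let $\Phi$ be the free group on $S$, and let $\Pi$ be the group of finitary permutations of $S$. Define
$$M=\bigoplus_{\pi\in\Pi}N,\qquad G=M\rtimes\Phi,$$
where $s\in S$ acts on the summand $\pi$ by $p(\pi^{-1}s)$. Identify $N$ with the summand $\pi=1$. Then conjugation by the generator $(\gamma,k)$ restricts to $\gamma$ on $N$.

The group $\Pi\rtimes\Sigma$ acts on $G$ as follows. It acts on $\Phi$ through $S$. An element $\pi'\in\Pi$ moves the summand $\pi$ identically onto the summand $\pi'\pi$. An element $\sigma\in\Sigma$ maps the summand $\pi$ onto the summand $\sigma\pi\sigma^{-1}$ by the automorphism $\sigma$. The product state $\varphi_M$ is invariant under $\Phi$ and under $\Pi\rtimes\Sigma$.

For an $m$-tuple $\mathbf s=(s_1,\dots,s_m)$ of distinct elements of $S$, put
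$$c_{\mathbf s}=m^{-1/2}(s_1+\dots+s_m).$$
By (5.4), $\|c_{\mathbf s}\|\le2$. In the finite von Neumann algebra $(L\Phi,\tau)$, write $c_{\mathbf s}=U_{\mathbf s}|c_{\mathbf s}|$ with $U_{\mathbf s}$ unitary. We choose this unitary once, in the von Neumann algebra of the free group of rank $m$, and transport it to each tuple. Then
$$\tau(c_{\mathbf s}U_{\mathbf s}^*)=\tau(|c_{\mathbf s}|)\ge\tfrac12\tau(|c_{\mathbf s}|^2)=\tfrac12.\tag{5.5}$$

Let $I$ be the free group with one generator $t_{\mathbf s}$ for each such tuple. Let $U:I\to\mathcal U(L\Phi)$ be the homomorphism with $U(t_{\mathbf s})=U_{\mathbf s}$. Put
$$W=\Big(\bigoplus_{a\in I}G\Big)\rtimes\operatorname{Sym}_{\rm fin}(I).$$
This group has the AP. Write $x\mapsto x^{(a)}$ for the $a$-th embedding of $G$ in $W$, and also for the induced embedding of $\mathcal A(G)$ in $\mathcal A(W)$. The group $I$ acts on $W$ by left translation of indices. The group $\Pi\rtimes\Sigma$ acts on $W$ through its simultaneous actions on $G$ and $I$.

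To define a state, let $(H_0,\xi_0)$ be the GNS space of $\varphi_M$. Let $G$ act on $H=H_0\otimes\ell^2\Phi$, with $M$ acting on the first factor and $\Phi$ acting diagonally. By Fell absorption this is a representation of $C_r^*G$. Put $\xi_a=\xi_0\otimes U(a)^*\delta_1$. Then $W$ acts on $\bigotimes_{a\in I}(H,\xi_a)$. The vector $\bigotimes_a\xi_a$ gives the positive definite function
$$\psi\big((x_ag_a)_a\,\nu\big)=\prod_a\varphi_M(x_a)\,\tau\Big(g_a\,U\big((\nu^{-1}a)^{-1}a\big)\Big),\tag{5.6}$$
where $x_a\in M$, $g_a\in\Phi$ and $\nu\in\operatorname{Sym}_{\rm fin}(I)$.

For finite $J\subset I$, the representation of $G^J\rtimes\operatorname{Sym}(J)$ on $H^{\otimes J}$ is weakly contained in the regular one, since this is true of its restriction to the finite-index subgroup $G^J$. Hence $\psi$ is a state on $C_r^*W$. By (5.6) it is invariant under $I$ and under $\Pi\rtimes\Sigma$. Set
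$$\mathsf B(X)=\big(W,\ \psi,\ I\rtimes(\Pi\rtimes\Sigma)\big),$$
with $\iota$ given by $N\subset G^{(1)}$ and the inclusion of $\Sigma$. A morphism of systems induces compatible inclusions of $S,\Phi,\Pi,G,I$ and $W$, and these preserve (5.6). So $\mathsf B$ is an enlargement.

Let $z_{\mathbf s}\in W$ be the transposition of the indices $1$ and $t_{\mathbf s}$. Define the self-adjoint **test element**
$$h_{\mathbf s}=c_{\mathbf s}^{(1)}\,z_{\mathbf s}\,(c_{\mathbf s}^*)^{(1)}.$$
By (5.5) and (5.6),
$$\|h_{\mathbf s}\|\le4,\qquad\psi(h_{\mathbf s})=|\tau(c_{\mathbf s}U_{\mathbf s}^*)|^2\ge\tfrac14.$$
The test elements of $\mathsf B(X)$ form one $\Pi$-orbit. Fix a test element $h$ of $\mathsf B(\mathbf 1)$.

**Towers.** Let $\mathsf F$ be an enlargement. For integers $a\le b$, put $X_{[a,b]}=\mathsf F^{\,b-a+1}(X)$. Map this system to $X_{[a,b+1]}$ by $\iota$, and to $X_{[a-1,b]}$ by $\mathsf F^{\,b-a+1}(\iota_X)$. The resulting squares commute by naturality.

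The identity maps $X_{[a,b]}\to X_{[a+1,b+1]}$ induce an automorphism $w$ of the colimit $(N_\infty,\varphi_\infty,\Sigma_\infty)$. Define
$$(\mathsf{TF})(X)=(N_\infty,\ \varphi_\infty,\ \Sigma_\infty\rtimes_w\mathbb Z).$$
This is an enlargement, and the stage $[0,0]$ gives a map $\mathsf F\to\mathsf{TF}$.

**Kazhdan symmetry.** Let $\Sigma_0$ be the symmetry group of $\mathsf F(\mathbf 1)$. Call a finite tuple in a group *free* if it freely generates a free subgroup. By HNN extensions, embed $\Sigma_0$ in a countable group in which any two free tuples from $\Sigma_0$ of the same length are conjugate. Embed that group in a quotient $\Lambda$ of $\Lambda_*$.

If $\mathsf F(X)=(N,\varphi,\Sigma)$, then $\Sigma_0\subset\Sigma$ naturally. Put $\Sigma'=\Sigma*_{\Sigma_0}\Lambda$ and
$$(\mathsf{KF})(X)=\Big(\bigoplus_{\Sigma'/\Sigma}N,\ \bigotimes\varphi,\ \Sigma'\Big),$$
with the action induced from that of $\Sigma$ on $N$. If $\Sigma\subset\Sigma_1$, the normal form theorem for amalgams gives $\Sigma'\subset\Sigma_1'$ and $\Sigma'\cap\Sigma_1=\Sigma$. So $\mathsf{KF}$ is an enlargement, and the trivial coset gives a map $\mathsf F\to\mathsf{KF}$. The symmetry group of $(\mathsf{KF})(\mathbf 1)$ is $\Lambda$.

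### 5.3 The transfinite sequence

For countable ordinals $\alpha$, define
$$\mathsf F_{<0}=\mathsf D\circ\mathsf B,\qquad \mathsf F_{<\alpha}=\operatorname*{colim}_{\beta<\alpha}\mathsf F_\beta\quad(\alpha>0),\qquad \mathsf F_\alpha=\mathsf K(\mathsf T\mathsf F_{<\alpha}).$$
Both $\mathsf B$ and $\mathsf D$ map to $\mathsf D\circ\mathsf B$, and hence compatibly to all these enlargements. Write
$$\mathsf F_\alpha(\mathbf 1)=(N_\alpha,\varphi_\alpha,\Lambda_\alpha).$$
Then $\Lambda_\alpha$ is a quotient of $\Lambda_*$, the element $h$ lies in $C_r^*N_\alpha$, and $\varphi_\alpha(h)\ge1/4$.

**Theorem 5.2.** *Every $\Lambda_\alpha$-invariant state $\omega$ on $\mathcal N_\alpha(N_\alpha)$ satisfies $\omega(h)\le1/8$.*

*Proof of Proposition 4.1 from Theorem 5.2.* Put $N=N_{\alpha+1}$ and extend $\varphi_{\alpha+1}$ to a state $\tilde\varphi$ on $\mathcal A(N)$. Suppose every $(T_k)\in\mathcal N_{\alpha+1}(N)$ satisfied $\operatorname{dist}(T_k,C_r^*N)\to0$. Then the limit of $\tilde\varphi(T_k)$ along a free ultrafilter would define an invariant state with value at least $1/4$ on $h$. This contradicts Theorem 5.2.

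So there is a sequence with $q_\alpha(T_k)\to0$ and $\limsup\operatorname{dist}(T_k,C_r^*N)>0$. A scalar multiple of a suitable term is the required $T$. ∎

## 6. Frames

A **$\beta$-frame of size $n$** in a system $(N,\varphi,\Sigma)$ consists, for $1\le i\le n$, of

* automorphisms $\gamma_i\in\Sigma$,
* *weights* $Z_i\in C_r^*N$,
* sequences $Y_i=(Y_i(k))_k\in\mathcal N_\beta(N)$.

It has **bound** $K$ if, for all $k$,
$$\operatorname{row}(Y_i(k))\le K,\qquad\operatorname{col}\big(\gamma_i^{-1}(Z_i-Y_i(k))\big)\le K.$$
It has **variation** $v$ if, for all $k,l$,
$$\operatorname{row}(Y_i(k)-Y_i(l))\le v,\qquad\operatorname{col}\big(\gamma_i^{-1}(Y_i(k)-Y_i(l))\big)\le v.$$
It is **free** if $(\gamma_i)$ is a free tuple.

A frame with bound $K$ has variation $2K$. Morphisms carry frames to frames. An element $\sigma\in\Sigma$ transports a frame to $(\sigma\gamma_i\sigma^{-1},\sigma Z_i,\sigma Y_i)$. Both operations preserve bound, variation and freeness.

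Frames are useful for two reasons. By (5.2), an invariant state $\omega$ on $\mathcal N_\beta(N)$ satisfies
$$\Big|\frac1n\sum_i\omega(Z_i)\Big|\le\frac{2K}{\sqrt n}.\tag{6.1}$$
And by the definition of $q_\beta$,
$$q_\beta(Y_i(1))\le v.\tag{6.2}$$

The wreath enlargement contracts variation.

**Lemma 6.1.**

(a) *Suppose $X$ has a $\beta$-frame of size $nm$, bound $K$ and variation $v$, whose weights all equal a contraction $f$. Then $\mathsf B(X)$ has a free $\beta$-frame of size $n$ with weights of the form $fh_{\mathbf s_i}$, bound $2+4(K+1)/\sqrt m$ and variation $4v/\sqrt m$.*

(b) *For every $n$, $\mathsf B(\mathbf 1)$ has a $0$-frame of size $n$ and bound $2$ whose weights are test elements.*

*Proof.* (a) Index the frame by pairs $(i,j)$ with $i\le n$ and $j\le m$. Choose distinct $s_{ij}\in S$ with $p(s_{ij})=\gamma_{ij}$. Put $\mathbf s_i=(s_{ij})_j$, and write $c_i,t_i,z_i$ for $c_{\mathbf s_i},t_{\mathbf s_i},z_{\mathbf s_i}$. In $\mathcal A(G)$, put
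$$a_i(k)=m^{-1/2}\sum_jY_{ij}(k)s_{ij}.$$
Since $s_{ij}$ implements $\gamma_{ij}$ on $\mathcal A(N)$,
$$\operatorname{row}(Y_{ij}(k)s_{ij})\le K,\qquad\operatorname{col}\big((f-Y_{ij}(k))s_{ij}\big)\le K.$$

Let $F$ be the group generated by the $s_{ij}$. Take the projections $e_{s_{ij}}$ in the coordinate $(F,1)$ of $\Omega_G$. By (5.3), the family
$$d_{ij}=Y_{ij}(k)s_{ij}-fe_{s_{ij}}s_{ij}=f(1-e_{s_{ij}})s_{ij}-(f-Y_{ij}(k))s_{ij}$$
has row and column norms at most $K+1$. The elements $a_i^0=m^{-1/2}\sum_jfe_{s_{ij}}s_{ij}$ satisfy $\operatorname{row}(a_i^0)\le1$ and $\operatorname{col}(fc_i-a_i^0)\le1$. Lemma 5.1, applied to $G\to\Phi$, therefore gives
$$\operatorname{row}(a_i(k)),\ \operatorname{col}(fc_i-a_i(k))\ \le\ 1+\frac{2(K+1)}{\sqrt m}.\tag{6.3}$$
The same lemma gives
$$\operatorname{row}(a_i(k)-a_i(l)),\ \operatorname{col}(a_i(k)-a_i(l))\ \le\ \frac{2v}{\sqrt m}.\tag{6.4}$$

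For $x\in\mathcal A(G)$, define $L_i(x)=x^{(1)}z_i(c_i^*)^{(1)}\in\mathcal A(W)$. Conjugation by $z_i$ exchanges $G^{(1)}$ and $G^{(t_i)}$, and $G^{(1)}$ centralizes $G^{(t_i)}$. By functoriality of $\mathcal A$, it follows that $L_i(x)=z_i(c_i^*)^{(1)}x^{(t_i)}$. Hence
$$t_i^{-1}(L_i(x))=t_i^{-1}\big(z_i(c_i^*)^{(1)}\big)\,x^{(1)}.$$
Since $\|c_i\|\le2$, every family $(x_i)$ satisfies
$$\operatorname{row}(L_i(x_i))\le2\operatorname{row}(x_i),\qquad\operatorname{col}\big(t_i^{-1}(L_i(x_i))\big)\le2\operatorname{col}(x_i).\tag{6.5}$$

Take the automorphisms $t_i$, the weights $L_i(fc_i)=fh_{\mathbf s_i}$, and the sequences $(L_i(a_i(k)))_k$. These sequences lie in $\mathcal N_\beta(W)$ by §4.1. The bound and the variation follow from (6.3)–(6.5).

(b) Choose any distinct $s_{ij}\in S$ and put $a_i(k)=m^{-1/2}\sum_je_{s_{ij}}s_{ij}$, with the projections now taken in the coordinate $(F,k)$. These sequences lie in $\mathcal N_0(G)$. Apply $L_i$ and use (5.3) and (6.5). ∎

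Part (b) and (6.1) give $|\omega(h)|\le4/\sqrt n$ for all $n$. This proves Theorem 5.2 for $\alpha=0$.

The next lemma turns the induction hypothesis into frames.

**Lemma 6.2.** *Assume Theorem 5.2 for $\beta$. For every $L\ge1$, the system $\mathsf F_\beta(\mathbf 1)$ has a $\beta$-frame of size $m^L$ and bound $4(\sqrt m/100)^L$ whose weights all equal $(\bar h-\frac18)_+$. Here $\bar h$ is a convex combination of translates of $h$.*

*Proof.* Put $A=\mathcal N_\beta(N_\beta)$ and represent $\mathcal M=A^{**}$ in standard form, with conjugation $J$. Let $u$ be the canonical implementation of $\Lambda_\beta$, and let $P$ be the projection onto its invariant vectors. By hypothesis, $PhP\le\frac18P$.

Let $h_r$ be the average of the translates of $h$ by the $m^r$ words of length $r$ in the $\kappa_j$. By (5.1), $h_rP\to PhP$ in norm. By induction, $h_r^dP\to(PhP)^d$ for each $d\ge1$. Polynomial approximation gives $\|(h_r-\frac18)_+P\|\to0$. Choose $\bar h=h_r$ so that $f=(\bar h-\frac18)_+$ satisfies $\|fP\|\le10^{-4L}$.

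Let $\gamma_j$ run over the $m^L$ words of length $L$. Since $\|f\|\le4$, (5.1) gives
$$\Big\|f\sum_ju(\gamma_j)\Big\|\le5m^L10^{-4L}.$$
It therefore suffices to prove
$$\inf_{Y_j\in A}\Big[\operatorname{row}(Y_j)^2+\operatorname{col}\big(\gamma_j^{-1}(f-Y_j)\big)^2\Big]\le\tfrac12\|f\|\,\Big\|f\sum_ju(\gamma_j)\Big\|.\tag{6.6}$$
Indeed, the right side is at most $10m^L10^{-4L}$, which is less than the square of the required bound.

Apply minimax over pairs of states of $A$. The left side of (6.6) becomes the supremum, over unit vectors $\zeta,\eta$ in the positive cone, of
$$\sum_j\inf_{Y\in A}\big[\|Y^*\zeta\|^2+\|(f-Y)\eta_j\|^2\big],\qquad\eta_j=u(\gamma_j)\eta.$$
By Kaplansky's density theorem, the infima may be taken over $\mathcal M$.

Fix $j$ and let $e\in\mathcal M$ be the support of $\eta_j$. The relative modular operator $\Delta\ge0$ of $(\zeta,\eta_j)$ has the following properties [Ar, §2]:

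* it vanishes on $(\mathcal M\eta_j)^\perp$;
* $\mathcal M\eta_j+(\mathcal M\eta_j)^\perp$ is a core for $\Delta^{1/2}$;
* $\Delta^{1/2}x\eta_j=Jex^*\zeta$ for $x\in\mathcal M$.

For $Y\in\mathcal Me$ we have $\|Y^*\zeta\|=\|\Delta^{1/2}Y\eta_j\|$. Approximate $(1+\Delta)^{-1}f\eta_j$ in the graph norm of $\Delta^{1/2}$ by such vectors $Y\eta_j$. This bounds the $j$-th infimum by
$$\langle\Delta(1+\Delta)^{-1}f\eta_j,f\eta_j\rangle\le\tfrac12\langle\Delta^{1/2}f\eta_j,f\eta_j\rangle=\tfrac12\langle Jf^*\zeta,f\eta_j\rangle.$$
The last equality holds because $JeJ$ fixes $f\eta_j$. Summing over $j$ proves (6.6). ∎

## 7. The induction step

Let $\alpha>0$ and assume Theorem 5.2 for all $\beta<\alpha$. Let $N$ and $\Sigma$ be the group and the symmetry group of the tower $(\mathsf T\mathsf F_{<\alpha})(\mathbf 1)$. Call the subsystems $\mathbf 1_{[a,b]}$ its *stages*. A frame is **local** if it comes from a stage. Transport by $\Sigma$ preserves locality.

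The tower has two properties.

**(T1)** For each stage $(N',\varphi',\Sigma')$ there is a symmetry $s$ in a later stage such that:

* $N'$ commutes with $sN'$;
* $\Sigma'$ and $s\Sigma's^{-1}$ generate their direct product;
* $\Sigma'$ fixes $sN'$ pointwise, and $s\Sigma's^{-1}$ fixes $N'$ pointwise.

This holds because the inclusion $\mathbf 1_{[a,b]}\to\mathbf 1_{[a,b+1]}$ factors through $\mathsf D(\mathbf 1_{[a,b]})$.

**(T2)** That inclusion also factors through $\mathsf B(\mathbf 1_{[a,b]})$, and all test elements of the latter are $\Sigma$-translates of $h$.

Indeed, by naturality the composite $\mathsf B(\mathbf 1)\to\mathsf B(\mathbf 1_{[a,b]})\to\mathbf 1_{[a,b+1]}$ equals the composite $\mathsf B(\mathbf 1)\to\mathbf 1_{[b+1,b+1]}\to\mathbf 1_{[a,b+1]}$. So one test element is $w^{b+1}(h)$, and the others are its $\Pi$-translates.

### 7.1 Frames adapted to one state

Let $\varphi$ be an arbitrary $\Sigma$-invariant state on $C_r^*N$. Let $(H,\xi)$ be its GNS space, $u$ the representation of $\Sigma$ on $H$, and $P$ the projection onto the invariant vectors. Recall that $Px$ lies in the closed convex hull of the orbit of $x$.

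**Lemma 7.1.** *For each self-adjoint $a\in C_r^*N$ there is a unique self-adjoint operator $\hat a$ commuting with $C_r^*N$ and $u(\Sigma)$ such that $\hat a\xi=Pa\xi$. The map $a\mapsto\hat a$ is linear, positive, unital and constant on $\Sigma$-orbits.*

*Proof.* Let $0\le a\le1$ and $b\ge0$ lie in a stage. Choose a convex combination $\bar a$ of translates of $a$ with $\bar a\xi$ close to $Pa\xi$. By (T1), some translate $s(\bar a)$ commutes with $b$, and $s(\bar a)\xi$ is equally close to $Pa\xi$. Hence
$$0\le\langle bPa\xi,\xi\rangle\le\varphi(b).$$
By density this holds for all $0\le a\le1$ and $b\ge0$. A positive functional dominated by $\varphi$ is given by a positive contraction in the commutant, which yields $\hat a$. Uniqueness holds because $\xi$ is separating for the commutant. The remaining assertions follow from uniqueness. ∎

Fix $\beta<\alpha$. Call $(n,K,v)$ **attainable** if, for every $\varepsilon>0$, there is a local $\beta$-frame of size $n$, bound $K$ and variation $v$ whose weights all equal some $f$ with $0\le f\le1$ and $\varphi(f)>1-\varepsilon$.

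**Lemma 7.2.** *Let $a=a^*\in C_r^*N$ satisfy $\hat a\ge\delta>0$. Suppose that for every $\varepsilon>0$ there is a local $\beta$-frame of size $n$, bound $K$ and variation $v$ such that*
$$\|PZ_i^*\xi-\hat a\xi\|<\varepsilon\quad\text{for all } i.\tag{7.1}$$
*Then $(n,K/\delta+1,v/\delta)$ is attainable. If the given frames are free, it is attainable by free frames.*

*Proof.* **Step 1: removing $P$ from (7.1).** Fix $\varepsilon$. Consider all local frames with the given size, bound and variation that satisfy (7.1). For the last assertion, consider only the free ones. Let $\mathcal V\subset H^n$ be the set of their vectors $(Z_i^*\xi)_i$. This set is $\Sigma$-invariant.

Suppose two such frames $(\gamma_i,Z_i,Y_i)$ and $(\gamma_i',Z_i',Y_i')$ come from one stage, and take $s$ as in (T1). Then
$$\Big(\gamma_i\cdot s\gamma_i's^{-1},\ \tfrac12(Z_i+sZ_i'),\ \tfrac12(Y_i+sY_i')\Big)$$
is again such a frame. Indeed, the new automorphism acts as $\gamma_i$ on the first summands and as $s\gamma_i's^{-1}$ on the second. So the triangle inequality preserves the bound, the variation and (7.1). Freeness is preserved because the product in (T1) is direct.

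Choose $x\in\mathcal V$ with $\|x\|^2<\inf_{\mathcal V}\|\cdot\|^2+\varepsilon^2$. Given $\sigma\in\Sigma$, choose $s$ for a stage containing both the frame of $x$ and its transport by $\sigma$. Then $\frac12(x+u_sx)$ and $\frac12(x+u_su_\sigma x)$ lie in $\mathcal V$. The parallelogram law gives
$$\|x-u_sx\|<2\varepsilon,\qquad\|x-u_su_\sigma x\|<2\varepsilon.$$
So $\|x-u_\sigma x\|<4\varepsilon$ for all $\sigma$, and hence $\|x-Px\|\le4\varepsilon$. The frame of $x$ therefore satisfies
$$\|Z_i^*\xi-\hat a\xi\|<5\varepsilon.$$

**Step 2: normalizing the weights.** Let $\bar a$ be a convex combination of translates of $a$, and put $g=\max(\bar a,\delta)^{-1}$. Then $\|g\|\le1/\delta$. Since $\bar a$ commutes with $\hat a$,
$$\|g\xi-\hat a^{-1}\xi\|\le\delta^{-2}\|\bar a\xi-\hat a\xi\|.$$
The right side can be made arbitrarily small. Also
$$Z_i^*\hat a^{-1}\xi-\xi=\hat a^{-1}(Z_i^*\xi-\hat a\xi).$$
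So we can arrange that $D_i=1-gZ_i$ satisfies $\|D_i^*\xi\|<6\varepsilon/\delta$. Put
$$f=\Big(1+\sum_iD_iD_i^*\Big)^{-1/2},\qquad \tilde Y_i(k)=fgY_i(k)+fD_i.$$
Then $0\le f\le1$, $\operatorname{row}(fD_i)\le1$, and
$$f-\tilde Y_i(k)=fg(Z_i-Y_i(k)).$$
Thus $(\gamma_i,f,\tilde Y_i)$ has bound $K/\delta+1$ and variation $v/\delta$. Finally, $\varphi(f)\ge1-36n\varepsilon^2/\delta^2$.

The new frame is local provided $g$ lies in a stage. This can be arranged by an arbitrarily small self-adjoint norm perturbation of $\bar a$. ∎

**Lemma 7.3.** *Suppose $\hat h\ge\frac18+\eta$ for some $\eta>0$. Then $(m^l,27,v)$ is attainable by free frames for all $l\ge1$ and $v>0$.*

*Proof.* The frame of Lemma 6.2 comes from the stage $[0,0]$. Its weight $a=(\bar h-\frac18)_+$ satisfies $\hat a\ge\hat h-\frac18\ge\eta$. By Lemma 7.2, $(m^L,K_0,v_0)$ is attainable, where
$$K_0=4\eta^{-1}(\sqrt m/100)^L+1,\qquad v_0=8\eta^{-1}(\sqrt m/100)^L.$$

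Now suppose $(nm,K,v)$ is attainable. Lemma 6.1(a) and (T2) give free local frames with weights $fh_{\mathbf s_i}$, and
$$\|Ph_{\mathbf s_i}f\xi-\hat h\xi\|\le4\|(1-f)\xi\|\le4\varphi(1-f)^{1/2}.$$
Apply Lemma 7.2 with $a=h$ and $\delta=1/8$. The new bound is $17+32(K+1)/\sqrt m$. So, with $\theta=32/\sqrt m\le0.32$, the triple
$$(n,\ 18+\theta K,\ \theta v)$$
is attainable by free frames.

Take $L=l+r$ and repeat this step $r$ times. We obtain size $m^l$, bound at most $18/0.68+\theta^rK_0$, and variation $\theta^rv_0$. Since $\theta\sqrt m/100=0.32$, both $\theta^rK_0$ and $\theta^rv_0$ tend to $0$ as $r\to\infty$. As $18/0.68<27$, the lemma follows. ∎

### 7.2 Frames that work for all states

Fix $n=m^l$ and a free $n$-tuple $(t_i)$ in $\Sigma\subset\Lambda_\alpha$.

**Lemma 7.4.** *Let $\beta<\alpha$ and $v,\varepsilon>0$. Then $\mathsf F_\alpha(\mathbf 1)$ has a $\beta$-frame with automorphisms $t_i$, bound $27$, variation $v$ and a common weight $0\le f\le1$, such that*
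$$\chi(4f-h)\ge-\tfrac18-\varepsilon$$
*for every $\Lambda_\alpha$-invariant state $\chi$ on $C_r^*N_\alpha$.*

*Proof.* The common weights $0\le f\le1$ of frames with these automorphisms, bound and variation form a convex set $\mathcal W$ containing $0$. By minimax it suffices to show, for each $\chi$, that
$$\sup_{f\in\mathcal W}\chi(4f-h)\ge-\tfrac18.\tag{7.2}$$

Apply Lemma 7.1 to the restriction of $\chi$ to $C_r^*N$. For $\eta>0$, let $e$ be the spectral projection of $\hat h$ for $[\frac18+\eta,\infty)$, and put $\mu=\|e\xi\|^2$. Then
$$\chi(h)=\langle\hat h\xi,\xi\rangle\le\tfrac18+\eta+4\mu.$$

If $\mu>0$, then $\varphi=\mu^{-1}\langle\,\cdot\,e\xi,\xi\rangle$ is an invariant state with $\mu\varphi\le\chi|_{C_r^*N}$. Its GNS space is $eH$, and it satisfies the hypothesis of Lemma 7.3. That lemma gives free frames whose weights have $\varphi(f)$ arbitrarily close to $1$.

By the construction of $\mathsf K$, an element of $\Lambda_\alpha$ transports each such frame to one with automorphisms $t_i$. This does not change $\chi(f)$. So $\sup_{\mathcal W}\chi(f)\ge\mu$, which is also true when $\mu=0$. Letting $\eta\to0$ proves (7.2). ∎

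We need to pass from states on $C_r^*N_\alpha$ to states on sequences.

**Lemma 7.5.** *Let $\Lambda_*$ act on a unital C\*-algebra $A$. Let $(a_k)$ be a bounded self-adjoint sequence with $\chi(a_k)\ge0$ for all $k$ and all invariant states $\chi$ on $A$. Then $\omega((a_k))\ge0$ for every invariant state $\omega$ on $\ell^\infty(\mathbb N,A)$.*

*Proof.* Assume $\|a_k\|\le1$ and fix $\varepsilon>0$. For any state $\chi$ on $A$, put $d(\chi)=\sum_j\|\chi\circ\kappa_j-\chi\|$. There is $\delta>0$ such that every state with $d(\chi)\le\delta$ is within $\varepsilon$ of an invariant state. This follows from (5.1) and the Powers–Størmer inequality in the standard form of $A^{**}$. Consequently
$$\chi(a_k)+\delta^{-1}d(\chi)\ge-\varepsilon$$
for all states $\chi$. By minimax there are self-adjoint $b_{jk}\in A$ with $\|b_{jk}\|\le1/\delta$ and
$$a_k+\sum_j\big(\kappa_j(b_{jk})-b_{jk}\big)\ge-2\varepsilon.$$
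The sequences $(b_{jk})_k$ are bounded, so $\omega((a_k))\ge-2\varepsilon$. ∎

### 7.3 End of the proof of Theorem 5.2

Choose a nondecreasing sequence $\beta_k<\alpha$ such that every $\beta<\alpha$ is at most some $\beta_k$. Fix $\varepsilon>0$. For each $k$, apply Lemma 7.4 with $\beta=\beta_k$ and $v=1/k$. Let $f_k$ be the weight of the resulting frame, and let $y_i(k)$ be the first term of its $i$-th sequence.

By (6.2), $q_{\beta_k}(y_i(k))\le1/k$. Since $q_\beta$ increases with $\beta$ and $q_0$ dominates the distance to each $\mathcal A_l$, it follows that
$$y_i=(y_i(k))_k\in\mathcal N_\alpha(N_\alpha).$$
The sequence $\mathbf f=(f_k)$ also lies in this algebra, and
$$\operatorname{row}(y_i)\le27,\qquad\operatorname{col}\big(t_i^{-1}(\mathbf f-y_i)\big)\le27.$$

Let $\omega$ be an invariant state on $\mathcal N_\alpha(N_\alpha)$. By (5.2), $\omega(\mathbf f)\le54/\sqrt n$. By Lemmas 7.4 and 7.5, $\omega(4\mathbf f-h)\ge-\frac18-\varepsilon$. Therefore
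$$\omega(h)\le\frac18+\varepsilon+\frac{216}{\sqrt n}.$$
Let $\varepsilon\to0$ and $n=m^l\to\infty$. This proves Theorem 5.2, and with it Proposition 4.1, Theorems B and C, and Corollary D. ∎
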